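\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\jx{\langle x\rangle}
\def\jz{\langle z\rangle}
\def\e{\varepsilon}
\def\T{\mathcal{T}}

\title[NLS with a potential in 2D]{Sharp decay and modified scattering for NLS\\ with generic and non-generic potentials in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Schr\"odinger equation in the plane with the long-range nonlinearity $|u|u$ and a decaying real potential without bound states. We prove that small localized solutions decay at the sharp rate $t^{-1}$ for all times and exhibit modified scattering. The potential may be large, it need not be symmetric, and nothing is assumed at zero energy. For generic potentials we also find the behavior on bounded sets: the amplitude is of order $t^{-1}(\log t)^{-2}$ and the phase correction is of order $\log\log t$.

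We adapt an idea of Polneau from dimension one, and bound the threshold contribution to the weighted norm by a restriction type inequality in time. This gives the scale-critical growth. We then go below that growth by means of a cancellation in the non-generic case, and an almost conserved renormalized zero frequency in the generic case.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
i\partial_tu=Hu+\lambda|u|u,\qquad H=-\Delta+V(x),\qquad u(0)=u_0,
\end{equation}
where $u:\R_t\times\R^2_x\to\C$, $\lambda\in\R$, and $V$ is real and decaying. The data are small in
\[
\Sigma=\{u\in H^2(\R^2):|x|^2u\in L^2\},\qquad \|u\|_\Sigma=\|u\|_{H^2}+\||x|^2u\|_{L^2}.
\]
We call $V$ \emph{non-generic} if $H\varphi=0$ has a nonzero bounded solution, and \emph{generic} otherwise. The question is whether $u$ decays like a linear wave for all times, and what its asymptotics are.

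\subsection{Known facts}
In dimension $d$ the power $|u|^{2/d}u$ is the borderline long-range nonlinearity, and it produces a logarithmic phase correction. For $V=0$ and $d\le3$, solutions with prescribed modified asymptotics were built by Ozawa \cite{Oz} and Ginibre and Ozawa \cite{GO}. Hayashi and Naumkin \cite{HN} proved decay and modified scattering for the Cauchy problem.

With a potential, the Cauchy problem has been studied at length for $d=1$. Generic potentials, or odd solutions, were treated by Naumkin \cite{Na}, Delort \cite{De}, Germain, Pusateri and Rousset \cite{GPR}, and Chen and Pusateri \cite{CP1}. Chen and Pusateri \cite{CP2} allowed an even or odd zero-energy resonance. Polneau \cite{Po} allowed any resonance, up to times $\exp(c\e^{-2})$ for data of size $\e$.

Much less is known for $d=2$. Li and Zhao \cite{LZ} and Georgiev and Li \cite{GL} proved decay and scattering for powers strictly above the long-range one, under additional hypotheses on $V$. At the long-range power, Murphy and Nakanishi \cite{MN} ruled out linear scattering, and Kawamoto and Mizutani \cite{KM} solved the final state problem. See also \cite{OPT} for a recent commutator approach to variable coefficients. To our knowledge, the global $t^{-1}$ decay and modified scattering for the Cauchy problem \eqref{NLS} have been open for every nonzero decaying potential.

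The obstruction lies at zero energy. For generic $V$, the distorted Fourier transform of a test function typically behaves like $1/\log|k|$ near $k=0$. It then belongs to no space $H^s(\R^2)$ with $s>1$, whereas the method of \cite{HN} needs such a norm of the profile.

\subsection{Main result}
We assume:
\begin{itemize}
\item[(H1)] $V\in C^1(\R^2;\R)$ and $|V(x)|+\jx|\nabla V(x)|\lesssim\jx^{-5}$;
\item[(H2)] $H$ has no negative eigenvalue, that is, $H\ge0$.
\end{itemize}
By Lemma \ref{zero} there is then a unique real solution of $H\varphi=0$ such that, as $|x|\to\infty$,
\[
\varphi=1+o(1)\quad\text{if $V$ is non-generic},\qquad \varphi=\log|x|+O(1)\quad\text{if $V$ is generic}.
\]

\begin{theorem}\label{main}
Let $\lambda\in\R$ and assume \emph{(H1)} and \emph{(H2)}. There is $\e_0>0$ such that, if $\|u_0\|_\Sigma=\e\le\e_0$, then \eqref{NLS} has a unique solution $u\in C(\R;\Sigma)$, and
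\begin{equation}\label{decay}
\|u(t)\|_{L^\infty}\lesssim\e\langle t\rangle^{-1},\qquad t\in\R .
\end{equation}
There is $W$ with $\|W\|_{L^2}=\|u_0\|_{L^2}$ and $\|W\|_{L^\infty}\lesssim\e$ such that the function
\[
u_{\rm as}(t,x)=\frac1t\,e^{i|x|^2/4t}\,W\Big(\frac xt\Big)\exp\Big(-i\lambda\Big|W\Big(\frac xt\Big)\Big|\log t\Big)
\]
satisfies, for $t\ge3$,
\begin{equation}\label{scat}
\|u(t)-u_{\rm as}(t)\|_{L^2}\lesssim\e t^{-1/2}.
\end{equation}
Moreover, the following hold for $t\ge3$.
\begin{itemize}
\item[(i)] If $V$ is non-generic, then $\|u(t)-\varphi\,u_{\rm as}(t)\|_{L^\infty}\lesssim\e t^{-6/5}$.
\item[(ii)] If $V$ is generic, then $\big\||u(t)|-|u_{\rm as}(t)|\big\|_{L^\infty}\lesssim\e t^{-1}(\log t)^{-1/2}$, and there is $m_+\in\C$ with $|m_+|\lesssim\e$ such that
\begin{equation}\label{local}
u(t,x)=\frac{m_+\,\varphi(x)}{\pi i\,t(\log t)^2}\exp\Big(-\frac{i\lambda|m_+|}{2\pi}\log\log t\Big)+O\Big(\frac{\e\jx^{1/2}}{t(\log t)^{9/4}}\Big).
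\end{equation}
If $u_0=\e g$ with $g$ fixed, then $|m_+|=\e\,|\int g\varphi\,dx|+o(\e)$ as $\e\to0$.
\end{itemize}
\end{theorem}

\begin{remark}
The rate \eqref{decay} is attained by every nonzero solution, because \eqref{scat} gives $\liminf t\|u(t)\|_{L^\infty}\ge\|W\|_{L^\infty}>0$. Both cases occur with large potentials. Any nonzero $V\ge0$ satisfying (H1) is generic. If $\varphi>0$ is smooth and equals $1$ outside a ball, then $V=\Delta\varphi/\varphi$ is non-generic. For $\lambda=0$, the rate in \eqref{local} is that of Murata \cite{Mu1}; see also \cite{EG2}.
\end{remark}

\subsection{Ideas of the proof}
\subsubsection{Bootstrap norms}
Write $u=t^{-1}e^{i|x|^2/4t}p$. We control $\|p\|_{L^\infty}$ and the $L^2$ norm of
\[
Z=t\,e^{i|x|^2/4t}Hp=\big(\tfrac14(x+2it\nabla)^2+t^2V\big)u .
\]
This operator, and its commutator with the equation, come from Cuccagna, Georgiev and Visciglia \cite{CGV}. The scale-critical growth is $\|Z\|_{L^2}\sim t^{1/2}$. Critical norms were used for almost global results in \cite{MP,Po}. For a global result we need $t^{-1/2}\|Z\|_{L^2}$ to be integrable against $dt/t$. We then bound $p$ by averaging it at scale $\sqrt t$ and solving an ODE along rays, in the spirit of \cite{LS,IT}.

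\subsubsection{The restriction inequality}
The equation for $Z$ contains spatially localized sources of size one. Their $L^1_tL^2_x$ norm grows like $t$, which is too large. Such terms are estimated in \cite{CP2} by smoothing estimates that require a vanishing at zero frequency. The key idea of \cite{Po} is that no vanishing is needed to reach the critical growth. A point source $G(t)\delta(x)$ acts on the profile through $\widehat G(k^2)$, and
\[
\|\widehat G(k^2)\|_{L^2(\R)}\lesssim\|G\|_{L^{4/3}} .
\]
In the plane the corresponding inequality is $\|\widehat G(|k|^2)\|_{L^2(\R^2)}\lesssim\|G\|_{L^2}$. For a bounded source on $[0,t]$ it gives $t^{1/2}$, which is again the critical growth. Lemma \ref{restr} is a version for $H$, with a loss $\sqrt{\log t}$.

\subsubsection{Going below the critical growth}
Near the origin, $p$ is close to a multiple $\beta(t)\varphi$. In the non-generic case, both the linear and the nonlinear source generated by $\beta\varphi$ lie in the range of $H$. An integration by parts in time then gains a power of $t$.

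In the generic case there is no such cancellation, and we prove instead that $\beta=O((\log t)^{-2})$. As in \cite{Po}, the value of the transform at zero frequency has to be redefined. Here the right quantity is $m=\int u\,(a+\log|x|)\,dx$, where $a+\log|x|$ is the asymptotic form of $\varphi$. We show that $|m|$ is almost conserved and that $\beta\approx m/(\pi i(\log t)^2)$. After the loss in Lemma \ref{restr}, the gain over the critical growth is $(\log t)^{-3/2}$, which is enough.

\subsubsection*{Organization of the paper}
Section \ref{s2} describes the solutions at zero energy, and Section \ref{s3} contains the linear estimates. In Section \ref{s4} we decompose $p$. Sections \ref{s5} and \ref{s6} contain the $L^2$ and $L^\infty$ estimates. The bootstrap is closed in Section \ref{s7}.

\subsection*{Notation}
We write $\|\cdot\|_q$ for the $L^q(\R^2)$ norm and $\|\cdot\|_{1,2}=\|\cdot\|_1+\|\cdot\|_2$. Implicit constants depend only on $V$ and $\lambda$. We set $N(z)=|z|z$, $M=e^{i|x|^2/4t}$, $\widetilde V=2V+x\cdot\nabla V$ and $\chi_R=\chi(\cdot/R)$, where $\chi\in C_c^\infty$ equals $1$ on the unit disc. We use the commutator identity
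\begin{equation}\label{comm}
[x\cdot\nabla,H]=-2H+\widetilde V .
\end{equation}
We also use the Gagliardo--Nirenberg inequalities
\begin{equation}\label{GN}
\|\nabla g\|_4\lesssim\|g\|_\infty^{1/2}\|\Delta g\|_2^{1/2},\qquad \|\nabla g\|_8\lesssim\|g\|_\infty^{1/4}\|\Delta g\|_2^{3/4}.
\end{equation}
The map $N$ is $C^1$ on $\C=\R^2$. Its second derivative is smooth and homogeneous of degree zero away from $0$, and we put $D^2N(0)=0$. For $g\in H^2_{\rm loc}$,
\begin{equation}\label{chain}
\Delta N(g)=DN(g)\Delta g+D^2N(g)[\nabla g,\nabla g]=O(|g||\Delta g|+|\nabla g|^2)\quad\text{a.e.}
\end{equation}

\section{Linear theory at zero energy}\label{s2}

Let $Y$ be the space of continuous functions with $\|g\|_Y=\sup\jx^{-1/2}|g|<\infty$. For $g\in Y$ set
\[
\T g(x)=g(x)-\frac1{2\pi}\int\log|x-y|\,V(y)g(y)\,dy .
\]
The dichotomy below is classical \cite{Mu2,JN}. We prove it in the form that we need.

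\begin{lemma}\label{zero}
The solutions of $Hg=0$ in $Y$ are the multiples of one real function $\varphi$. There are $a,b\in\R$ such that $\T\varphi=a$, $\int V\varphi=2\pi b$ and
\begin{equation}\label{phias}
|\nabla^j(\varphi-a-b\log|x|)|\lesssim|x|^{-1-j},\qquad|x|\ge1,\quad j=0,1,2.
\end{equation}
After normalization, either $b=1$ (the generic case), or $b=0$, $a=1$ and $\inf\varphi>0$ (the non-generic case). Fix $\chi_0\in C_c^\infty$ with $\int\chi_0\varphi=1$. Then
\begin{equation}\label{fred}
\Big\|g-\varphi\int\chi_0g\Big\|_Y\lesssim\inf_{c\in\C}\|\T g-c\|_Y,\qquad g\in Y .
\end{equation}
\end{lemma}

\begin{proof}
The operator $\T-1$ maps the unit ball of $Y$ to functions with bounded gradient and logarithmic growth, so it is compact. Hence $\T$, followed by the projection $Y\to Y/\C$, is Fredholm of index one. Its kernel $\mathcal N$ therefore has dimension at least one. Since $\Delta\T g=-Hg$, Liouville's theorem shows that $\mathcal N=\{g\in Y:Hg=0\}$.

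Let $g\in\mathcal N$, $a=\T g$ and $2\pi b=\int Vg$. We have $|Vg|\lesssim\jx^{-9/2}$. Splitting the integral at $|y|=|x|/2$ gives \eqref{phias} for $g$ and $j=0,1$. The case $j=2$ follows from the interior gradient estimate for $\Delta\partial_jg=\partial_j(Vg)$.

Suppose that $g\neq0$ is real and $b=0$. Consider the form $\mathfrak q(h)=\int|\nabla h|^2+Vh^2$ on real bounded functions with $\nabla h\in L^2$. It is nonnegative there, by (H2) and because in the plane there are cutoffs that increase to $1$ with gradients tending to $0$ in $L^2$. Integration by parts gives $\mathfrak q(|g|)=\mathfrak q(g)=0$. Thus $H|g|=0$, and Harnack's inequality shows that $g$ never vanishes; say $g>0$.

We claim that $a\ne0$. Otherwise the circular mean $\mu(r)>0$ of $g$ satisfies $\mu\to0$, $r\mu'\to0$ and $|(r\mu')'|\lesssim r^{-4}\mu$. Integrating twice from infinity gives $\mu(r)\lesssim r^{-3}\sup_{s\ge r}\mu(s)$. So $\mu$ vanishes for large $r$, a contradiction.

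It follows that $g\mapsto(a,b)$ is injective on $\mathcal N$. Green's identity gives $a_1b_2=a_2b_1$ for any two elements of $\mathcal N$, so $\dim\mathcal N=1$. Finally, \eqref{fred} holds because a Fredholm operator is bounded below on a closed complement of its kernel.
\end{proof}

\section{Linear estimates: dispersion and restriction}\label{s3}

\begin{proposition}\label{disp}
For $t\ne0$ we have $\|e^{-itH}\|_{L^1\to L^\infty}\lesssim|t|^{-1}$.
\end{proposition}

\begin{proof}
This is explicit for $V=0$. Otherwise, suppose $|V|\lesssim\jx^{-\gamma}$. The bound for $e^{-itH}P_{ac}$ is due to Schlag \cite{Sc} when $\gamma>3$ and $Hg=0$ has no nonzero bounded solution. It is due to Erdo\u gan and Green \cite[Theorem 1.1]{EG1} when $\gamma>4$ and there is a bounded solution, but no nonzero solution in $L^q$ with $2\le q<\infty$. These spectral conditions are expressed in terms of solutions in \cite{JN,EG1}. By Lemma \ref{zero}, one of the two holds.

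There are no positive eigenvalues and no singular continuous spectrum \cite{Ag}. There are no other eigenvalues, by (H2) and Lemma \ref{zero}. Hence $P_{ac}=1$.
\end{proof}

The next lemma is the planar counterpart of \cite[Lemma 5.5]{Po}. As there, the proof reduces to a convolution inequality in time.

\begin{lemma}\label{restr}
If $T\ge2$ and $I$ is an interval of length at most $T$, then
\[
\Big\|\int_Ie^{isH}F(s)\,ds\Big\|_2\lesssim\sqrt{\log T}\,\Big(\int_I\|F(s)\|_{1,2}^2\,ds\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
By unitarity and Proposition \ref{disp},
\[
|\langle e^{isH}F(s),e^{is'H}F(s')\rangle|\lesssim\langle s-s'\rangle^{-1}\|F(s)\|_{1,2}\|F(s')\|_{1,2}.
\]
Integrate over $I\times I$ and apply Schur's test.
\end{proof}

A slowly varying source in the range of $H$ obeys a better bound.

\begin{lemma}\label{range}
Let $\psi\in H^2_{\rm loc}$ satisfy $|\psi|\lesssim\jx^{-1}$, $|\nabla\psi|\lesssim\jx^{-2}$ and $|H\psi|\lesssim\jx^{-4}$. With $I$ and $T$ as above and $c\in C^1(I)$,
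\[
\Big\|\int_Ie^{isH}c(s)H\psi\,ds\Big\|_2\lesssim T^{1/4}\sqrt{\log T}\,\sup_I\big(|c|+T^{1/2}|c'|\big).
\]
\end{lemma}

\begin{proof}
Let $R=T^{1/4}$ and write $H\psi=H(\chi_R\psi)+e_R$, where
\[
e_R=(1-\chi_R)H\psi+2\nabla\chi_R\cdot\nabla\psi+\psi\Delta\chi_R .
\]
Then $\|e_R\|_{1,2}\lesssim R^{-1}$ and $\|\chi_R\psi\|_{1,2}\lesssim R$. Use $e^{isH}H=-i\partial_se^{isH}$ to integrate by parts in the first term. The boundary terms are $O(R\sup|c|)$. By Lemma \ref{restr}, the two remaining integrals are bounded by a multiple of $\sqrt{T\log T}\,\sup(R^{-1}|c|+R|c'|)$.
\end{proof}

\section{Decomposition of the amplitude}\label{s4}

\subsection{Preliminaries}
The group $e^{-itH}$ acts on $H^2=D(H)$. It also acts on $\Sigma$, because $[H,|x|^2]$ maps $\Sigma$ to $L^2$. By \eqref{GN} and \eqref{chain}, $\|N(u)\|_\Sigma\lesssim\|u\|_\infty\|u\|_\Sigma$. A contraction in a ball of $L^\infty_t\Sigma$, with the $L^\infty_tL^2$ metric, gives a unique local solution in $C_t\Sigma$. It conserves the $L^2$ norm and extends as long as $\|u\|_\infty$ stays bounded. For each $T_0$ and all small enough $\e$, it exists on $[0,T_0]$, and there
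\begin{equation}\label{lwp}
\|u(t)\|_\Sigma\le C(T_0)\e,\qquad\|u(t)-e^{-itH}u_0\|_\Sigma\le C(T_0)\e^2 .
\end{equation}

From now on $t\ge T_*$, where $T_*$ is a large constant depending on $V$. The function $p$ defined by $u=t^{-1}Mp$ solves
\begin{equation}\label{peq}
iD_tp=Hp+\frac\lambda tN(p),\qquad D_t=\partial_t+\frac xt\cdot\nabla .
\end{equation}
We set
\[
\eta=\|p\|_\infty,\qquad\zeta=\sqrt t\,\|Hp\|_2=t^{-1/2}\|Z\|_2,\qquad\nu=\eta+\zeta,\qquad\beta=\int\chi_0\,p\,dx .
\]

Let $G_t(x)=G_1(x/\sqrt t)=\frac1{2\pi}K_0(|x|/\sqrt t)$ be the kernel of $(t^{-1}-\Delta)^{-1}$. It is positive, and
\begin{equation}\label{G}
\begin{gathered}
\|G_t\|_1=t,\qquad\|G_t\|_2\lesssim\sqrt t,\qquad\|G_t*h\|_\infty\lesssim\log t\,\|h\|_{1,2},\\
|\nabla G_t|\lesssim|x|^{-1}e^{-|x|/2\sqrt t},\qquad\|G_1(\cdot+z)-G_1\|_{1,2}\lesssim|z|^{1/2}.
\end{gathered}
\end{equation}
For an absolute constant $c_0>0$ and all $x\ne0$,
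\begin{equation}\label{Gexp}
2\pi G_t(x)=-\log|x|+\log(c_0\sqrt t)+O(t^{-1/4}|x|^{1/2}).
\end{equation}
The operator $A=(1-t\Delta)^{-1}=t^{-1}G_t*$ averages at scale $\sqrt t$. We put $p^\flat=Ap$. Since $(t^{-1}-\Delta)p=t^{-1}p+Hp-Vp$, we have
\begin{equation}\label{LS}
p+G_t*(Vp)=p^\flat+G_t*Hp .
\end{equation}
Let $\alpha(t)$ be the value of \eqref{LS} at $x=0$. By \eqref{G}, $|\alpha-p^\flat(0)|\lesssim\zeta$.

\subsection{The resonant component}
Let $L(t)=a+b\log(c_0\sqrt t)$. Thus $L=1$ in the non-generic case, and $L=\frac12\log t+O(1)$ in the generic case.

\begin{lemma}\label{inner}
We have
\[
\|p-\beta\varphi\|_Y+\|Mp-\beta\varphi\|_Y\lesssim t^{-1/4}\nu,\qquad|L\beta-\alpha|\lesssim t^{-1/4}(\log t)\,\nu .
\]
\end{lemma}

\begin{proof}
By \eqref{G}, the right side of \eqref{LS} equals $\alpha+O(t^{-1/4}|x|^{1/2}\nu)$. Inserting \eqref{Gexp} on the left gives
\begin{equation}\label{Tp}
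\T p=\alpha-\frac{\log(c_0\sqrt t)}{2\pi}\int Vp+O(t^{-1/4}\jx^{1/2}\nu).
\end{equation}
The bound on $p-\beta\varphi$ follows from \eqref{fred}. The bound on $Mp-\beta\varphi$ follows from $|M-1|\lesssim t^{-1/4}|x|^{1/2}$. Hence $\T p(0)=a\beta+O(t^{-1/4}\nu)$ and $\int Vp=2\pi b\beta+O(t^{-1/4}\nu)$. Evaluating \eqref{Tp} at $x=0$ gives the last bound.
\end{proof}

\subsection{Singular and regular parts}
Define
\[
r=p\quad\text{if $V$ is generic},\qquad r=p-\beta\varphi\quad\text{if $V$ is non-generic}.
\]
In both cases $Hr=Hp$ and $\|r\|_\infty\lesssim\eta$. Put
\[
\sigma=\|r\|_Y+t^{-1/4}\nu,\qquad\omega=\zeta+\sigma .
\]
By Lemma \ref{inner},
\begin{equation}\label{sig}
\sigma\lesssim\frac{|\alpha|}{\log t}+t^{-1/4}\nu\quad\text{(generic)},\qquad\sigma\lesssim t^{-1/4}\nu\quad\text{(non-generic)}.
\end{equation}
In particular $\sigma\log t\lesssim\nu$ and $\omega\lesssim\nu$. As in \eqref{LS}, we can write
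\[
r=r_S+r_R,\qquad r_S=-G_t*(Vr),\qquad r_R=Ar+G_t*Hp .
\]

\begin{lemma}\label{dec}
The following bounds hold:
\begin{gather}
\|r_R\|_\infty\lesssim\nu,\qquad\|\Delta r_R\|_2\lesssim t^{-1/2}\omega,\qquad\|\nabla r_R\|_4^2\lesssim t^{-1/2}\nu\omega,\label{rR}\\
\|\nabla r_S\|_2^2\lesssim\sigma^2\log t,\qquad\|\nabla r_S\|_4\lesssim\sigma,\label{rS}\\
\|p-p^\flat\|_2\lesssim\sqrt t\,\omega,\label{pflat}\\
\|p-p^\flat\|_\infty\lesssim\zeta+\sigma\log t\ \ \text{(generic)},\qquad\|p-\varphi p^\flat\|_\infty\lesssim\zeta+\sigma\log t\ \ \text{(non-generic)}.\label{pinf}
\end{gather}
In both cases,
\begin{equation}\label{eta}
\eta\lesssim\|p^\flat\|_\infty+\zeta+t^{-1/4}(\log t)\,\nu .
\end{equation}
\end{lemma}

\begin{proof}
We have $|Vr|\lesssim\sigma\jx^{-9/2}$. So $\|r_S\|_2\lesssim\sqrt t\,\sigma$ and $\|r_S\|_\infty\lesssim\sigma\log t$. Since $-\Delta r_R=Hp+t^{-1}r_S$, we get \eqref{rR} from \eqref{G} and \eqref{GN}.

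For \eqref{rS}, split $\nabla G_t$ at $|x|=1$ and use Young's inequality. The inner part is bounded in $L^1$. The outer part is $O(\sqrt{\log t})$ in $L^2$ and $O(1)$ in $L^4$.

In the generic case $p-p^\flat=G_t*Hp+r_S$, which gives \eqref{pflat} and \eqref{pinf}. In the non-generic case there is the additional term
\[
-\beta\,G_t*(V\varphi)=-\beta\,G_t*\Delta(\varphi-1)=\beta(1-A)(\varphi-1).
\]
Since $\int V\varphi=0$, we have $\widehat{V\varphi}(k)=O(|k|)$. By Plancherel's theorem this term is $O(\eta\sqrt{\log t})$ in $L^2$, which proves \eqref{pflat}. Next we use the three bounds
\[
\|A(\varphi-1)\|_\infty\lesssim t^{-1/4}\|\varphi-1\|_4,\qquad|\beta-p^\flat(0)|\lesssim\zeta+\sigma\log t,\qquad|p^\flat(x)-p^\flat(0)|\lesssim\eta\,t^{-1/2}|x| .
\]
Together with $|\varphi-1|\lesssim\jx^{-1}$, they show that the additional term equals $(\varphi-1)p^\flat+O(\zeta+\sigma\log t)$. This proves \eqref{pinf}. Finally, \eqref{eta} follows from \eqref{pinf}, \eqref{sig} and $|\alpha|\lesssim\|p^\flat\|_\infty+\zeta$.
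\end{proof}

\section{$L^2$ estimates}\label{s5}

\begin{proposition}\label{L2}
Let $T_*\le T\le T'\le2T$, and suppose that $\nu\le1$ on $[T,T']$. Then
\[
\|Z(T')\|_2\le\|Z(T)\|_2+C\sqrt T\sup_{[T,T']}\big(\nu\omega+\sigma\sqrt{\log t}\,\big).
\]
\end{proposition}

\begin{proof}
Apply $t^2H$ to \eqref{peq} and use \eqref{comm}. For $Z=tMHp\in C_tL^2$ this gives, in the sense of distributions,
\[
(i\partial_t-H)Z=M\big(i\widetilde Vp+\lambda HN(p)\big).
\]
The right side is locally bounded in time with values in $L^2$, so Duhamel's formula applies. By \eqref{chain} and $DN(p)p=2N(p)$,
\[
HN(p)=DN(p)Hp+Q(p),\qquad Q(p)=-VN(p)-D^2N(p)[\nabla p,\nabla p].
\]
We show that
\begin{equation}\label{Zeq}
(i\partial_t-H)Z=E_1+E_2+E_3,\qquad\|E_1\|_2\lesssim t^{-1/2}\nu\omega,\qquad\|E_2\|_{1,2}\lesssim\sigma,
\end{equation}
where $E_3$ vanishes in the generic case and is explicit otherwise.

\emph{Step 1: generic potentials.} Here $p=r$, so
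\[
|i\widetilde Vp+\lambda HN(p)|\lesssim\big(\eta|Hp|+|\nabla r_R|^2\big)+\big(\jx^{-5}|r|+|\nabla r_S|^2\big).
\]
By \eqref{rR}, the first bracket obeys the bound for $E_1$. By \eqref{rS} and $\sigma\log t\lesssim1$, the second obeys the bound for $E_2$.

\emph{Step 2: non-generic potentials.} Now $p=\beta\varphi+r$, with $\varphi\simeq1$, $|\nabla\varphi|\lesssim\jx^{-2}$ and $|\beta|\lesssim\eta$. Since $\varphi>0$,
\[
Q(\beta\varphi)=-N(\beta)\big(V\varphi^2+2|\nabla\varphi|^2\big)=N(\beta)H(\varphi^2).
\]
For $z'\ne0$ we have $|D^2N(z)-D^2N(z')|\lesssim|z-z'|/|z'|$. Therefore
\[
|Q(p)-Q(\beta\varphi)|\lesssim\jx^{-4}|r|+|\nabla r|^2+\jx^{-2}|\nabla r| .
\]
The first two terms, together with $\widetilde Vr$ and $DN(p)Hp$, are bounded as in Step 1. By H\"older's inequality, \eqref{rR} and \eqref{rS}, the third satisfies
\[
\|\jx^{-2}\nabla r\|_{1,2}\lesssim\|\nabla r\|_4\lesssim\sigma+t^{-1/4}\nu\lesssim\sigma .
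\]
We are left with $M\big(i\beta\widetilde V\varphi+\lambda N(\beta)H(\varphi^2)\big)$. The function in brackets is $O(\eta\jx^{-4})$, so replacing $M$ by $1$ costs $O(t^{-1/4}\eta)$ in $L^1\cap L^2$. By \eqref{comm}, $\widetilde V\varphi=-H(x\cdot\nabla\varphi)$. Hence \eqref{Zeq} holds with
\[
E_3=-i\beta\,H(x\cdot\nabla\varphi)+\lambda N(\beta)\,H(\varphi^2-\varphi).
\]
By \eqref{phias}, both $x\cdot\nabla\varphi$ and $\varphi^2-\varphi$ satisfy the hypotheses of Lemma \ref{range}. Testing \eqref{peq} against $\chi_0$ gives $|\beta'|\lesssim t^{-1/2}\zeta+t^{-1}\eta$. So $E_3$ contributes to Duhamel's formula at most
\[
CT^{1/4}\sqrt{\log T}\,\sup\nu\lesssim\sqrt{T\log T}\,\sup\sigma .
\]

\emph{Step 3: conclusion.} In both cases, estimate $E_1$ in $L^1_tL^2_x$, and estimate $E_2$ by Lemma \ref{restr}.
\end{proof}

\section{$L^\infty$ estimates}\label{s6}

\subsection{The equation along rays}
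Let $w(t,y)=p(t,ty)$ and $w^\flat(t,y)=p^\flat(t,ty)$. By \eqref{peq}, $w\in C^1_tL^2$. Hence $w^\flat=(1-t^{-1}\Delta_y)^{-1}w\in C^1_tH^2$.

\begin{proposition}\label{rays}
If $\nu\le1$, then
\[
i\partial_tw^\flat=\frac\lambda t|w^\flat|w^\flat+\mathcal R,\qquad\|\mathcal R\|_{L^\infty_y}\lesssim t^{-1}\omega,\qquad\|\mathcal R\|_{L^2_y}\lesssim t^{-3/2}\omega .
\]
\end{proposition}

\begin{proof}
We have $A-1=tA\Delta$ and $[D_t,t\Delta]=-\Delta$. Hence $[D_t,A]=t^{-1}A(1-A)$. Applying $A$ to \eqref{peq} gives $iD_tp^\flat=\lambda t^{-1}N(p^\flat)+AR$, where
\[
R=Hp+\frac it(p-p^\flat)+\frac\lambda t\big(N(p)-N(p^\flat)\big)+\lambda\Delta N(p^\flat).
\]
By \eqref{GN} and \eqref{chain},
\[
\|\Delta N(p^\flat)\|_2\lesssim\eta\|\Delta p^\flat\|_2=\eta\,t^{-1}\|p-p^\flat\|_2 .
\]
So \eqref{pflat} gives $\|R\|_2\lesssim t^{-1/2}\omega$. It remains to use $\|A\|_{L^2\to L^2}\le1$ and $\|A\|_{L^2\to L^\infty}\lesssim t^{-1/2}$, and to set $x=ty$.
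\end{proof}

\subsection{The renormalized zero frequency}
In this subsection $V$ is generic. Put
\[
\ell(x)=a+\log|x|,\qquad m(t)=\int u(t,x)\ell(x)\,dx,\qquad\theta(z)=\jz^{-2}\log(2+|z|+|z|^{-1}).
\]
The integral converges because $u(t)\in\Sigma$. The weight $\theta$ belongs to $L^{4/3}$, and $\jz^{3/4}\theta\in L^2$.

\begin{lemma}\label{sp}
There is $\gamma(t)=2\pi i\log t+O(1)$ such that, for all $g\in\Sigma$,
\[
\Big|\int e^{i|z|^2/4}\ell(\sqrt t\,z)g(z)\,dz-\gamma(t)g(0)\Big|\lesssim\log t\int\theta\,|\Delta g|\,dz .
\]
\end{lemma}

\begin{proof}
For $\rho(s)=1$ or $\rho(s)=\log s$, define
\[
I(s)=2ie^{is^2/4}\rho(s)+2i\int_s^\infty e^{i\tau^2/4}\rho'(\tau)\,d\tau,\qquad\Theta(z)=\int_{|z|}^\infty I(s)\frac{ds}s .
\]
Then $I'=-se^{is^2/4}\rho$, so $I$ has a limit $I(0)$ at zero. At infinity, $I=2ie^{is^2/4}\rho+O(s^{-2})$. One integration by parts shows that $|\Theta|\lesssim\theta$. Moreover,
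\[
\Delta\Theta=e^{i|z|^2/4}\rho(|z|)-2\pi I(0)\delta .
\]
We may test this identity against $g\in\Sigma$ by density. Since $I(0)=2i$ for $\rho=1$, and $\ell(\sqrt t\,z)=a+\frac12\log t+\log|z|$, the lemma follows.
\end{proof}

\begin{proposition}\label{mprop}
We have
\begin{gather}
m=\gamma\alpha+O(\omega\log t),\label{malpha}\\
im'=\frac\lambda t|\alpha|\,m+\frac1t\,O\big(|m|\omega+\nu^{1/2}\omega^{3/2}\log t+t^{-1/4}\nu\big).\label{mode}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: the linear terms.} Test \eqref{NLS} against $\chi_R\ell$, integrate in time, and let $R\to\infty$. This gives
\[
im'=\Big(-2\pi u(t,0)+\int V\ell u\Big)+\lambda\int N(u)\ell .
\]
The bracket vanishes when $u$ is replaced by $\varphi$. Indeed, $\T\varphi(0)=a$ and $\int V\varphi=2\pi$ give $\int V\ell\varphi=2\pi\varphi(0)$. By Lemma \ref{inner}, the bracket is therefore $O(t^{-5/4}\nu)$.

\emph{Step 2: rescaling.} Let $P$, $P_S$, $P_R$ be the functions $p$, $r_S$, $r_R$ evaluated at $x=\sqrt t\,z$. They belong to $\Sigma$, and $P=P_S+P_R$. We have
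\[
m=\int e^{i|z|^2/4}\ell(\sqrt t\,z)P\,dz,\qquad\int N(u)\ell\,dx=\frac1t\int e^{i|z|^2/4}\ell(\sqrt t\,z)N(P)\,dz .
\]
Note that $P_R(0)=\alpha$. Put $\varpi=\nu^{1/4}\omega^{3/4}$, so that $\omega\lesssim\varpi$. By \eqref{rR}, \eqref{GN} and Morrey's inequality,
\[
\|\Delta P_R\|_2\lesssim\omega,\qquad\|\nabla P_R\|_8\lesssim\varpi,\qquad|P_R(z)|\lesssim|\alpha|+\varpi|z|^{3/4}.
\]
Also $P_S(z)=-\int G_1(z-y/\sqrt t)V(y)p(y)\,dy$. So Minkowski's inequality gives
\[
\|\jz^2P_S\|_2+\|\jz^2P_S\|_4\lesssim\int\langle y\rangle^2|Vp|\,dy\lesssim\sigma .
\]

\emph{Step 3: stationary phase.} We have $|\ell(\sqrt t\,z)|\lesssim(\log t)\jz^2\theta(z)$. So $P_S$ contributes $O(\sigma\log t)$ to $m$. Lemma \ref{sp} applied to $P_R$ then gives \eqref{malpha}.

For the nonlinear term, \eqref{chain} and H\"older's inequality give
\begin{align*}
\int\theta\,|\Delta N(P_R)|\,dz&\lesssim(|\alpha|+\varpi)\omega+\varpi^2,\\
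\int\jz^2\theta\,|N(P)-N(P_R)|\,dz&\lesssim\int\jz^2\theta\,|P_S|\big(|P_R|+|P_S|\big)\,dz\lesssim\sigma(|\alpha|+\varpi+\sigma).
\end{align*}
By Lemma \ref{sp} applied to $N(P_R)$,
\[
t\int N(u)\ell\,dx=\gamma|\alpha|\alpha+O\big((|\alpha|\omega+\varpi^2)\log t\big).
\]
By \eqref{malpha}, we have $\gamma|\alpha|\alpha=|\alpha|m+O(|\alpha|\omega\log t)$ and $|\alpha|\log t\lesssim|m|+\omega\log t$. This proves \eqref{mode}.
\end{proof}

\section{Bootstrap argument, asymptotics and concluding remarks}\label{s7}

Let $T_0\ge T_*$ and $\kappa=(\log T_0)^{-1/2}$. Define
\[
\Lambda(t)=(\log t)^{-3/2}\quad\text{(generic)},\qquad\Lambda(t)=t^{-1/5}\quad\text{(non-generic)}.
\]
With constants independent of $T_0$, for $t\ge T_0$,
\begin{equation}\label{Lam}
\Lambda(t)+\int_{T_0}^\infty\Lambda\,\frac{ds}s\lesssim\kappa,\qquad t^{-1/4}\log t\lesssim\kappa\Lambda(t),\qquad\sum_{j\ge0:\ 2^jT_0\le t}(2^jT_0)^{1/2}\Lambda(2^jT_0)\lesssim t^{1/2}\Lambda(t).
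\end{equation}
On an interval of existence $[T_0,T_1]$, set
\[
X_1=\sup\eta,\qquad X_2=\sup\zeta/\Lambda,\qquad X_3=\sup|m|,\qquad X=X_1+X_2+X_3 .
\]
In the non-generic case we put $X_3=0$.

\begin{proposition}\label{boot}
Suppose that \eqref{lwp} holds and $X\le1$. Then
\[
X\le C_1(T_0)\,\e+C_0(\kappa X+X^2),
\]
where $C_0$ does not depend on $T_0$, and neither constant depends on $T_1$.
\end{proposition}

\begin{proof}
We have $\nu\le X\le1$. In the generic case, \eqref{sig} and \eqref{malpha} give
\[
\sigma\lesssim\frac{|m|}{(\log t)^2}+\frac{\zeta+\sigma}{\log t}+t^{-1/4}\nu .
\]
For $T_*$ large, the term $\sigma/\log t$ is absorbed on the left. Using \eqref{Lam}, and \eqref{sig} in the non-generic case, we get in both cases
\begin{equation}\label{sigb}
\sigma\sqrt{\log t}\lesssim\Lambda\,(X_3+\kappa X),\qquad\omega\lesssim\Lambda X .
\end{equation}

In the generic case, the first term on the right of \eqref{mode} does not change $|m|$. The error there is $O(X^2t^{-1}(\log t)^{-5/4}+Xt^{-5/4})$. Hence
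\[
X_3\le C(T_0)\e+C(\kappa X+X^2).
\]
Next apply Proposition \ref{L2} on the dyadic intervals between $T_0$ and $t$, and sum using \eqref{Lam} and \eqref{sigb}. This gives
\[
X_2\le C(T_0)\e+C(X_3+\kappa X+X^2).
\]
Finally, Proposition \ref{rays} gives
\[
\|p^\flat(t)\|_\infty\le\|p^\flat(T_0)\|_\infty+C\int_{T_0}^t\omega\,\frac{ds}s\le C(T_0)\e+C\kappa X .
\]
By \eqref{eta}, $X_1\le C(T_0)\e+C\kappa X$. Insert the bound for $X_3$ into the bound for $X_2$, and add the three inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: decay.} Fix $T_0$ with $C_0\kappa\le\frac12$, and then take $\e_0$ small. The quantity $X$ is continuous in $T_1$, and it is $O(\e)$ for $T_1=T_0$. So Proposition \ref{boot} gives $X\lesssim\e$ on the whole interval of existence. Thus the solution is global forward in time and satisfies \eqref{decay}. Negative times follow by complex conjugation.

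The remaining estimates follow from \eqref{lwp} when $3\le t\le T_0$, so let $t\ge T_0$. We have $\omega\lesssim\e\Lambda$. Also $\sigma\lesssim\e(\log t)^{-2}$ in the generic case, and $\sigma\lesssim\e t^{-1/4}$ in the non-generic case.

\emph{Step 2: modified scattering.} Let $\Psi(t,y)=\lambda\int_{T_0}^t|w^\flat(s,y)|\,ds/s$. By Proposition \ref{rays}, $e^{i\Psi}w^\flat$ has a limit $W_0$, and
\begin{equation}\label{W0}
\|e^{i\Psi}w^\flat-W_0\|_2\lesssim\e t^{-1/2},\qquad\|e^{i\Psi}w^\flat-W_0\|_\infty\lesssim\e\int_t^\infty\Lambda\,\frac{ds}s .
\end{equation}
The time derivative of $\Psi-\lambda|W_0|\log t$ is $\lambda t^{-1}(|w^\flat|-|W_0|)$. So this function converges in $L^2$ to a real function $\Psi_\infty$, with error $O(\e t^{-1/2})$. Put $W=W_0e^{-i\Psi_\infty}$.

By \eqref{pflat}, $\|w-w^\flat\|_{L^2_y}\lesssim\e t^{-1/2}$. Hence
\[
\|w-We^{-i\lambda|W|\log t}\|_{L^2_y}\lesssim\e t^{-1/2},
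\]
which is \eqref{scat}. Conservation of mass gives $\|W\|_2=\|u_0\|_2$.

In the non-generic case the second bound in \eqref{W0} is $O(\e t^{-1/5})$. Then the phase also converges in $L^\infty$ at this rate, and \eqref{pinf} gives (i). In the generic case, \eqref{W0} and \eqref{pinf} give the first assertion of (ii).

\emph{Step 3: the local law.} Let $V$ be generic. The error in \eqref{mode} is $O(\e t^{-1}(\log t)^{-5/4})$. So $|m(t)|=m_\infty+O(\e(\log t)^{-1/4})$ for some $m_\infty\ge0$. By \eqref{malpha},
\[
|\alpha|=\frac{m_\infty}{2\pi\log t}+O\big(\e(\log t)^{-5/4}\big).
\]
Inserting this in \eqref{mode} and integrating, we find $m_+$ with $|m_+|=m_\infty$ and
\[
m(t)=m_+\exp\Big(-\frac{i\lambda|m_+|}{2\pi}\log\log t\Big)+O\big(\e(\log t)^{-1/4}\big).
\]
Lemma \ref{inner} and \eqref{malpha} give
\[
\beta=\frac{m}{\pi i(\log t)^2}+O\big(\e(\log t)^{-5/2}\big),\qquad tu=\beta\varphi+O(\e t^{-1/4}\jx^{1/2}).
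\]
This proves \eqref{local}.

\emph{Step 4: the size of $m_+$.} Let $u_0=\e g$ and $v(t)=e^{-itH}g$. For fixed $t$, \eqref{lwp} gives $m(t)=\e\int v(t)\ell+O_t(\e^2)$. By Step 3 it suffices to show that $\int v(t)\ell\to\int g\varphi$ as $t\to\infty$. Since $\int v(t)\varphi$ is conserved, we must show that $\int v(t)\psi\to0$ for $\psi=\varphi-\ell$.

Take $R=\sqrt t$. By \eqref{phias}, $\|\chi_R\psi\|_1\lesssim R$ and $\|H((1-\chi_R)\psi)\|_1\lesssim R^{-1}$. Also $\|v(s)\|_\infty\lesssim\langle s\rangle^{-1}$. Differentiating $\int v(s)(1-\chi_R)\psi$ in $s$, we obtain
\[
\Big|\int v(t)\psi\Big|\lesssim\frac Rt+\Big|\int g\,(1-\chi_R)\psi\Big|+\frac{\log t}R\longrightarrow0 .\qedhere
\]
\end{proof}

We end with three comments on the scope of the result.

First, interpolation between \eqref{decay} and \eqref{scat} gives $\|u-u_{\rm as}\|_q\lesssim\e t^{-1+1/q}$ for $2\le q<\infty$. This is smaller than $\|u_{\rm as}\|_q$ by a factor $t^{-1/q}$. For $q=\infty$ and generic $V$, we have identified the modulus of $u$ but not its phase uniformly in $x$. The $\log\log t$ law \eqref{local} shows that the phase near $x=0$ is not the one given by $u_{\rm as}$.

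Second, (H2) is the natural limit of the theorem, since small standing waves bifurcate from a negative eigenvalue. The absence of a condition at zero energy is also particular to low dimensions. For $d=3$, a nonnegative operator with a zero-energy resonance already fails the free linear decay rate.

Third, we have not tried to optimize the decay in (H1) or the exponents of the remainders.

\end{document}
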